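# Local Algorithms Solve Semidefinite Relaxations on Sparse Random Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract**—Semidefinite relaxations of max-cut, minimum bisection and maximum independent set are widely applied to sparse graphs. On random regular graphs and random lifts, their values can be derived from spectral theorems. On Erdős–Rényi graphs of bounded average degree, only separated upper and lower bounds have been available. In particular, it has been an open question how close local algorithms come to the optimum. We show that they attain it. For every average degree, the normalized value of each of these relaxations converges, and the limit is the supremum over local algorithms on a Galton–Watson tree. A corresponding formula holds for stochastic block models. It implies that, up to the Kesten–Stigum threshold, these relaxations have the same limit as on an Erdős–Rényi graph. The proof uses the description of message-passing fixed points as critical points of a Bethe free energy. We combine this stationarity with a counting bound to transfer dual certificates from the tree to the finite graph.

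## I. Introduction

Let $G$ be a graph with vertices $1,\dots,n$ and edge set $E$, and consider the semidefinite program (SDP)

$$\mathrm{OPT}(G):=\max_X\ \Phi_G(X)\quad\text{s.t. } X\succeq0,\ X_{ii}\le1, \tag{1}$$

with an objective of the form

$$\Phi_G(X):=\frac1n\sum_{i}\varphi_v(X_{ii})+\frac1n\sum_{\{i,j\}\in E}\varphi_e(X_{ij})+\varphi_0\Big(\frac{\mathbf 1^TX\mathbf 1}{n^2}\Big). \tag{2}$$

The functions $\varphi_v,\varphi_0:[0,1]\to\mathbb R$ and $\varphi_e:[-1,1]\to\mathbb R$ are continuous and concave. A basic example is the relaxation of minimum bisection used for community detection [2]–[5],

$$\mathrm{SDP}(G):=\max\Big\{\operatorname{tr}\big[(A-\tfrac dn\mathbf 1\mathbf 1^T)X\big]:\ X\succeq0,\ X_{ii}=1\Big\}, \tag{3}$$

where $A$ is the adjacency matrix and $d$ is the expected degree. The Goemans–Williamson relaxation of max-cut [6] and the Lovász number $\vartheta(G)$ [7] also fit this form, as we verify in Section IV. We are interested in the Erdős–Rényi graph $G(n,d/n)$ with $d$ fixed, and in its planted versions.

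Most exact results on such programs come from the spectrum. For random regular graphs, Friedman's theorem [8] supplies an optimal dual certificate for (3). For random lifts of a finite graph, Musipatla, O'Donnell, Schramm and Wu [9] determined the SDP value using the strong convergence theorem of [10]. In both cases the vertices have finitely many neighborhood types. In the dense regime, Potechin and Xu [11] recently found the asymptotics of $\vartheta(G(n,1/2))$.

The sparse Erdős–Rényi graph is harder, because a good certificate has to adapt to an irregular neighborhood of each vertex. Montanari and Sen [3] showed that $\mathrm{SDP}(G)/n=2\sqrt d+o(\sqrt d)$ for large $d$, and Javanmard, Montanari and Ricci-Tersenghi [4] studied fixed $d$ by the non-rigorous cavity method. Fan and Montanari [5] asked how well local algorithms solve (3). They proved that, for $d>1$,

$$2\sqrt d\Big(1-\frac1{d+1}\Big)-o(1)\le\frac{\mathrm{SDP}(G)}n\le2\sqrt d\Big(1-\frac1{2d}\Big)+o(1). \tag{4}$$

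The lower bound is achieved by a local algorithm, which is therefore within a factor $8/9$ of optimal. They also gave a better local algorithm, based on harmonic measure, whose value is numerically close to that of the SDP. For the Lovász number, the order $n/\sqrt d$ is known [12]. To our knowledge, neither the optimality of local algorithms nor the existence of the limit has been proved for these programs at fixed $d>1$.

This paper settles both questions for every $d$ and every program of the form (1). The starting point is an idea of Rangan, Schniter, Riegler, Fletcher and Cevher [1]. Extending the classical analysis of belief propagation (BP) [13], they showed that, for an arbitrary matrix, the fixed points of generalized approximate message passing are critical points of a Bethe-type energy containing a Gaussian upper bound on the entropy. We apply this viewpoint to a dual certificate. A positive definite certificate on the limiting tree defines a fixed point of Gaussian BP. By stationarity, its quadratic form is a derivative of the Bethe entropy, and a counting argument determines the sign of that derivative.

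Our first result (Theorem 1) makes this precise. It shows that an operator that is positive on the tree remains positive on bounded vectors of the random graph, once their local averages are removed. The main result (Theorem 2) shows that $\mathrm{OPT}(G)$ converges to the best value of a local algorithm. Theorem 3 shows that planted communities do not change the limit at or below the Kesten–Stigum threshold.

## II. Review of Local Algorithms and Related Methods

### A. Local Algorithms

We work with the stochastic block model. The vertices receive i.i.d. labels $s_i\in\{1,\dots,q\}$ with probabilities $p_a>0$. Given the labels, the edges are independent, and $\{i,j\}$ is present with probability $d_{s_is_j}/n$. Here $(d_{ab})$ is a fixed symmetric nonnegative matrix. The case $q=1$ is $G(n,d/n)$.

Let $(\mathbb T,o)$ be the labeled Galton–Watson tree in which the root label has law $p$, and a vertex with label $a$ has $\mathrm{Poisson}(p_bd_{ab})$ children with label $b$. The graph converges locally in probability to $\mathbb T$ [14, Ch. 3]. That is, for each $R$, the empirical law of the labeled balls $B_R(i)$ converges in probability to the law of $B_R(o)$. The degrees are uniformly integrable.

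> **Algorithm 1** Local algorithm
>
> **Require:** Radius $R$, dimension $k$, bounded measurable rule $F$.
> 1. Each vertex draws an independent uniform mark in $[0,1]$.
> 2. Each vertex $i$ collects the rooted ball $B_R(i)$, with its labels and marks.
> 3. $\sigma_i\gets F(B_R(i))\in\mathbb R^k$.
> 4. Return $X_{ij}=\sigma_i^T\sigma_j$.

The rule in Algorithm 1 depends only on the isomorphism class of the marked ball. We call it *feasible* if $\|F\|\le1$. Its value on the tree is

$$V(F):=\mathbb E\varphi_v(\|\sigma_o\|^2)+\frac12\mathbb E\sum_{j\sim o}\varphi_e(\sigma_o^T\sigma_j)+\varphi_0(\|\mathbb E\sigma_o\|^2). \tag{5}$$

Let $V^*$ be the supremum of $V(F)$ over all feasible rules, with $R$ and $k$ arbitrary.

Given $G$, the outputs at distant vertices are independent. Local convergence and Chebyshev's inequality therefore give $\Phi_G(X)\to V(F)$ in probability. Consequently,

$$\mathrm{OPT}(G)\ge V^*-o_P(1). \tag{6}$$

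### B. Operators on the Tree

Fix an integer $\Delta\ge1$. Let $G^\Delta$ be obtained by deleting every edge that has an endpoint of degree above $\Delta$. Let $T$ be the component of $o$ after the same operation on $\mathbb T$. Then $G^\Delta$ converges locally in probability to $T$. We write $V^*_\Delta$ for the analogue of $V^*$ on $T$.

Every local limit of finite marked graphs is *unimodular* [15]. This means that

$$\mathbb E\sum_jh(o,j)=\mathbb E\sum_jh(j,o) \tag{7}$$

for every isomorphism-invariant $h$ that is nonnegative, or bounded with finite range. One consequence is that a property holding almost surely at the root holds almost surely at all vertices.

Define a finite measure on edge-rooted trees by $\vec{\mathbb E}h:=\mathbb E\sum_{j\sim o}h(o,j)$. By (7), it is invariant under reversal of the edge. Conditioning on $T$ will mean conditioning on the isomorphism class of $(T,o)$ under $\mathbb E$, and on that of $(T,o,j)$ under $\vec{\mathbb E}$. These conventions agree: for a unimodular marking, the conditional law of the mark at either endpoint of the edge is its conditional law given the tree rooted at that endpoint.

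A *kernel* $Y$ consists of an integrable function $Y_{oo}$ of $(T,o)$ and an integrable symmetric function $Y_{oj}$ of $(T,o,j)$. A bounded kernel $M$, extended by zero to non-adjacent pairs, defines a bounded self-adjoint operator on $\ell^2(T)$. We call it a *tree operator* and write

$$\langle M,Y\rangle:=\mathbb E[M_{oo}Y_{oo}]+\vec{\mathbb E}[M_{oj}Y_{oj}],\qquad \tau(N):=\mathbb E N_{oo}. \tag{8}$$

A tree operator is *local* if its entries depend on neighborhoods of a fixed radius. It can then be evaluated on a finite graph, with value zero on neighborhoods that do not occur in $T$.

Taking conditional expectations gives uniformly bounded local operators $M^{(k)}$ whose entries converge almost surely to those of $M$. Hence $\psi(M^{(k)})\to\psi(M)$ strongly for every continuous $\psi$.

### C. Gaussian Belief Propagation

Suppose that $M\succeq aI$ almost surely for a constant $a>0$, and set $\Sigma=M^{-1}$. For adjacent $i$ and $j$, restrict $M$ to the component of $i$ after the edge $\{i,j\}$ is removed. Let $g_{i\to j}$ be the $(i,i)$ entry of the inverse of this restriction. The Schur complement formula gives

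$$\frac1{g_{i\to j}}=M_{ii}-\sum_{k\sim i,\,k\ne j}M_{ik}^2\,g_{k\to i}. \tag{9}$$

These are the fixed-point equations of Gaussian BP. The same formula gives the marginals

$$\frac1{\Sigma_{ii}}=M_{ii}-\sum_{k\sim i}M_{ik}^2\,g_{k\to i},\qquad \Sigma_{[ij]}^{-1}=\begin{pmatrix}1/g_{i\to j}&M_{ij}\\ M_{ij}&1/g_{j\to i}\end{pmatrix}, \tag{10}$$

where $\Sigma_{[ij]}$ is the $2\times2$ block on $\{i,j\}$.

### D. Counting Bounds

On a random graph, the number of vertex markings with prescribed local statistics is bounded by a Bethe entropy. This principle underlies the work of Bowen [16], Bordenave and Caputo [17], and Backhausz and Szegedy [18]. We need a weighted version, with colors constructed as in [17].

For a labeled graph with degrees at most $\Delta$, define

$$m_0(i\to j)=s_i,\qquad m_{r+1}(i\to j)=\big(s_i,\{\!\{m_r(k\to i):k\sim i,\ k\neq j\}\!\}\big),$$

where double braces denote a multiset. Fix $R$. The *color* of a directed edge is $c(i,j)=(m_R(i\to j),m_R(j\to i))$, and $\bar c$ denotes the reversed color. The *type* $t(i)$ consists of $s_i$ and the multiset of colors leaving $i$. There are finitely many colors and types. On a tree, they record the $R$-neighborhood of an edge and the $(R+1)$-ball of a vertex.

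A *test* consists of the following data:

- a radius $R$;
- for each type $t$, a Gaussian density $\gamma_t$ with rational mean and variance;
- for each color $c$, a positive rational-valued function $K_c$ on $\mathbb R^2$, with $K_{\bar c}(y,x)=K_c(x,y)$. These functions are constant on the cells of a common finite grid with rational breakpoints.

There are countably many tests.

Let $N_c$ be the number of directed edges of color $c$. For $x\in\mathbb R^n$, let $\nu_c^x$ be the empirical law of $x_i$ over these edges $(i,j)$. Define

$$W(x):=\prod_{\{i,j\}\in E}K_{c(i,j)}(x_i,x_j)\prod_{c:N_c>0}\Big(\iint K_c\,d\nu_c^x\,d\nu_{\bar c}^x\Big)^{-N_c/2}, \tag{11}$$

$$Z:=\int W(x)\prod_i\gamma_{t(i)}(x_i)\,dx. \tag{12}$$

**Definition 1.** A deterministic sequence of labeled graphs $G_n$ with degrees at most $\Delta$ is *typical* if it converges locally to $T$ and $\limsup n^{-1}\log Z\le0$ for every test.

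**Lemma 1.** *Every sequence of sizes $n\to\infty$ has a subsequence along which the graphs $G^\Delta$ are almost surely typical.*

*Proof:* See Appendix A. ∎

## III. Fixed Points of Gaussian Belief Propagation

Our first result relates the fixed point (9) to vectors on the finite graph. For a kernel $C$ with positive definite edge blocks, define the Gaussian Bethe entropy

$$H_B(C):=\frac12\mathbb E\log(2\pi eC_{oo})+\frac14\vec{\mathbb E}\log\Big(1-\frac{C_{oj}^2}{C_{oo}C_{jj}}\Big). \tag{13}$$

The associated Bethe free energy is $\frac12\langle M,C\rangle-H_B(C)$.

**Definition 2.** A random real marking $\zeta$ of $T$ is a *limit field* if $(T,o,\zeta)$ is the local limit of $(G_n,z_n)$ for some typical sequence $G_n$ and some vectors $z_n$ with $\sup_n\|z_n\|_\infty<\infty$.

The vectors $z_n$ may depend on the whole graph in any way.

**Theorem 1.** *Let $M$ be a tree operator. If $M\succeq aI$ almost surely for a constant $a>0$, then $\Sigma=M^{-1}$ is a critical point of the Bethe free energy. That is, for every bounded kernel $Y$,*

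$$\frac{d}{d\epsilon}H_B(\Sigma+\epsilon Y)\Big|_{\epsilon=0}=\frac12\langle M,Y\rangle. \tag{14}$$

*In addition,*

$$H_B(\Sigma)=\tfrac12\tau\big(\log(2\pi e\Sigma)\big). \tag{15}$$

*Now assume only that $M\succeq0$ almost surely. Then every limit field $\zeta$ satisfies*

$$\langle M,Y\rangle\ge0,\qquad\text{where } Y_{ij}=\operatorname{Cov}(\zeta_i,\zeta_j\mid T). \tag{16}$$

*Proof:* See Appendix B. ∎

Equations (14) and (15) are classical on finite trees [13]. The new statement is (16), and it has a short explanation. By (15), there is a Gaussian vector on $G_n$ whose true entropy matches its Bethe entropy. Adding $tz_n$ to this vector leaves the true entropy unchanged. By (14), it changes the Bethe entropy by about $\frac12t^2\langle M,Y\rangle$. The counting bound says that the Bethe entropy cannot fall below the true entropy, so the change must be nonnegative.

This argument has two antecedents. Backhausz and Szegedy [18] combined Gaussian smoothing with entropy inequalities to study almost eigenvectors of random regular graphs. Austin [19] related annealed entropy and determinants to spectral properties of Haar unitary matrices.

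Inequality (16) is weaker than a spectral theorem such as [8] or [10], since it does not detect localized eigenvectors. On the other hand, it allows $M$ to be an arbitrary bounded measurable function of the tree. This is the tradeoff that (1) requires, because the constraint $X_{ii}\le1$ already prevents localization.

## IV. Optimal Value of the Relaxation

### A. Optimality of Local Algorithms

Theorem 1 provides the converse to (6).

**Theorem 2.** *For every stochastic block model as in Section II-A, and all continuous concave $\varphi_v,\varphi_e,\varphi_0$,*

$$\mathrm{OPT}(G)\longrightarrow V^*\quad\text{in probability.} \tag{17}$$

*In particular, for each $\epsilon>0$ there is a feasible local algorithm, with radius and dimension independent of $n$, whose output satisfies $\Phi_G(X)\ge\mathrm{OPT}(G)-\epsilon$ with probability tending to one.*

*Proof:* See Appendix C. ∎

For $G(n,d/n)$ there are no labels, so the algorithm uses only the graph. For $q>1$ the rule may read the planted labels. In that case (17) is a formula for the limit and does not give an algorithm for an observer of $G$.

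We now apply the theorem to the three relaxations from the Introduction.

*Minimum bisection:* Take $\varphi_v=0$, $\varphi_e(x)=2x$ and $\varphi_0(y)=-dy$. Raising the diagonal of $X$ to one changes (2) by $O(1/n)$. Hence, on $G(n,d/n)$,

$$\frac{\mathrm{SDP}(G)}n\longrightarrow\ d\,\sup_F\Big(\mathbb E[\sigma_1^T\sigma_2]-\|\mathbb E\sigma_o\|^2\Big). \tag{18}$$

The supremum is over feasible rules. The vertices $1$ and $2$ are the roots of two independent copies of $\mathbb T$, joined by an edge. Thus the approximation factor $8/9$ of [5] improves to $1-\epsilon$ for every $\epsilon>0$.

*Max-cut:* Take $\varphi_v=\varphi_0=0$ and $\varphi_e(x)=(1-x)/2$. Then $n\,\mathrm{OPT}(G)$ is the Goemans–Williamson value.

*Lovász number:* Take $\varphi_v(x)=-x$, $\varphi_e(x)=-2|x|$ and $\varphi_0(y)=2\sqrt y$. We claim that $n\,\mathrm{OPT}(G)=\vartheta(G)$.

Recall from [7], [20] that $\vartheta$ is the maximum of $\mathbf 1^TX\mathbf 1/\operatorname{tr}X$ over nonzero $X\succeq0$ vanishing on $E$. It is also the maximum of $\mathbf 1^Tx$ subject to $X\succeq xx^T$, $X_{ii}=x_i$ and $X$ vanishing on $E$. An optimizer of the second program has $X_{ii}\le1$, $\operatorname{tr}X=\vartheta$ and $\mathbf 1^TX\mathbf 1\ge\vartheta^2$. It therefore has $n\Phi_G(X)\ge\vartheta$.

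Conversely, given any feasible $X$, add $|X_{ij}|\,vv^T$ with $v=e_i-\operatorname{sgn}(X_{ij})e_j$ for each edge. The resulting matrix $X'$ vanishes on $E$, and

$$n\Phi_G(X)\le2\sqrt{\mathbf 1^TX'\mathbf 1}-\operatorname{tr}X'\le2\sqrt{\vartheta\operatorname{tr}X'}-\operatorname{tr}X'\le\vartheta .$$

This proves the claim. Hence $\vartheta(G(n,d/n))/n$ converges for every $d$.

### B. The Kesten–Stigum Threshold

Suppose that every label has the same expected degree, $\sum_bp_bd_{ab}=d>0$. Then $P_{ab}=p_bd_{ab}/d$ is a Markov matrix that is reversible with respect to $p$. Let $\theta$ be its operator norm on the mean-zero functions in $L^2(p)$. The Kesten–Stigum threshold is $d\theta^2=1$.

**Theorem 3.** *If $d\theta^2\le1$, then every program of the form (1) has the same limit on the block model as on $G(n,d/n)$.*

*Proof:* See Appendix D. ∎

For two symmetric communities, the case $d\theta^2<1$ also follows from contiguity [21]. With many communities, the two models can be distinguished below the threshold by exhaustive search [22]. Theorem 3 shows that the value of (1) misses this difference at leading order. Banks, Mohanty and Raghavendra [23] proved a related lower bound for their SDP hierarchy in the degree-regular block model.

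## Conclusions

On sparse Erdős–Rényi graphs, the standard semidefinite relaxations of bisection, max-cut and independent set have limiting values, and local algorithms attain them. The main tool is the stationarity of the Gaussian Bethe free energy, which turns a first-moment bound into a positivity statement for arbitrary tree operators.

Several questions remain. The limit $V^*$ is given by a variational formula, and we have neither a closed form nor a bound on the radius needed for a given accuracy. Theorem 2 reduces the detection threshold of (3), studied in [4], to a problem on a tree, but we have not located that threshold. Higher levels of the sum-of-squares hierarchy are also outside the scope of (1).

## Appendix A: Proof of Lemma 1

We show that $\mathbb P(Z>e^{\sqrt n})\to0$ for each test. Since there are countably many tests, and local convergence holds in probability, the lemma then follows by a diagonal argument.

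Condition on the labels, the set $D$ of deleted edges, and the number $k_{ib}$ of neighbors of $i$ with label $b$ in $G^\Delta$, for all $i$ and $b$. Let $H$ be any simple graph with these numbers. Then $H\cup D$ has the same degrees as $G$, and its truncation is $H$. It also has the same probability as $G$, because it has the same number of edges between each pair of labels. Thus $G^\Delta$ is conditionally uniform among such graphs.

Give vertex $i$ a set of $k_{ib}$ half-edges aimed at label $b$. For each pair of labels, match the corresponding half-edges uniformly. Conditioned on being simple, the resulting multigraph has the law of $G^\Delta$.

With probability tending to one, each pair of labels has either no edges or at least $\sqrt n$ edges. For bounded degrees and a diverging number of edges, the probability of simplicity is bounded away from zero, in both the ordinary and the bipartite configuration model [24]. It therefore suffices to treat the uniform matching. Colors are defined on it by the same recursion, with half-edges in place of directed edges.

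Now condition on the colors of all half-edges. We claim that *every* matching that pairs each color $c$ with $\bar c$ reproduces these colors. To see this, note that $m_R$ determines $m_r$ for $r\le R$. The old and new partners of a half-edge have the same original value of $m_R$, and hence of each $m_r$. By induction on $r$, the new matching produces the same $m_r$ for all $r\le R$. The matching is thus conditionally uniform, independently in each class $\{c,\bar c\}$.

Fix $x\in\mathbb R^n$ and a class with $c\ne\bar c$. Let $N=N_c$, and suppose that the grid has $\ell$ intervals. Draw $N$ independent pairs from $\nu^x_c\otimes\nu^x_{\bar c}$, recording only the intervals in which they fall. With probability at least $(N+1)^{-2\ell}$, both lists have exactly the interval counts of the actual half-edges [25, Ch. 11]. On this event, the pairs have the law of the uniform matching, listed in random order. Since $K_c>0$,

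$$\mathbb E\prod_{\text{edges of the class}}K_c(x_i,x_j)\le(N+1)^{2\ell}\Big(\iint K_c\,d\nu_c^x\,d\nu_{\bar c}^x\Big)^{N}.$$

If $c=\bar c$, draw $N$ points and pair them consecutively. This gives the same bound with exponent $N/2$ on the integral.

Multiplying over the classes shows that the conditional mean of $W(x)$ is at most $n^{C}$, where $C$ depends only on the test, $q$ and $\Delta$. The product density in (12) is determined by the colors and labels. Hence $\mathbb EZ\le n^C$, and Markov's inequality completes the proof.

## Appendix B: Proof of Theorem 1

We first prove (14) and (15). We then derive an entropy inequality from typicality and expand it around the fixed point.

### A. Stationarity

Let $D_{[oj]}$ be the diagonal part of $\Sigma_{[oj]}$. By (9) and (10),

$$Q_{[oj]}:=\Sigma_{[oj]}^{-1}-D_{[oj]}^{-1}=\begin{pmatrix}M_{oj}^2\,g_{j\to o}&M_{oj}\\ M_{oj}&M_{oj}^2\,g_{o\to j}\end{pmatrix}.$$

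For every bounded kernel $Y$,

$$\begin{aligned}
\mathbb E\frac{Y_{oo}}{\Sigma_{oo}}+\frac12\vec{\mathbb E}\operatorname{tr}(Q_{[oj]}Y_{[oj]})
&\overset{(a)}=\mathbb E\Big[Y_{oo}\Big(\frac1{\Sigma_{oo}}+\sum_{j\sim o}M_{oj}^2g_{j\to o}\Big)\Big]+\vec{\mathbb E}[M_{oj}Y_{oj}]\\
&\overset{(b)}=\langle M,Y\rangle,
\end{aligned}\tag{19}$$

where (a) uses reversal invariance and (b) uses (10). The edge term of (13) is the logarithm of the determinant of the block divided by that of its diagonal part. Therefore the left side of (19) is twice the derivative in (14). This proves (14).

Next let $\Sigma(u)=(M+uI)^{-1}$ for $u\ge0$. Applying (14) to $M+uI$ gives

$$\frac d{du}H_B(\Sigma(u))=-\frac12\tau\big((M+uI)\Sigma(u)^2\big)=-\frac12\tau(\Sigma(u)).$$

This is also the derivative of $\frac12\tau(\log(2\pi e\Sigma(u)))$. Both functions equal $\frac12\log(2\pi e/u)+o(1)$ as $u\to\infty$. This proves (15).

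### B. An Entropy Inequality

For a law $\nu$ on $\mathbb R^2$ with marginals $\nu^1,\nu^2$, let $I(\nu)$ be its mutual information. We use three standard facts [26]. First, for positive $K$ with $\log K\in L^1(\nu)$,

$$I(\nu)\ge\int\log K\,d\nu-\log\iint K\,d\nu^1d\nu^2. \tag{20}$$

Second, $I(\nu)$ is the increasing limit of the mutual informations of its discretizations on nested grids that generate the Borel sets. Third, $I$ is lower semicontinuous under weak convergence.

**Lemma 2.** *Let $\zeta$ be a limit field, $M$ a tree operator, and $\psi:\mathbb R\to(0,\infty)$ continuous. Set $C=\psi(M)$. Given $T$, let $\xi\sim\mathcal N(0,C)$ be independent of $\zeta$, and let $x=\xi+\zeta$. If $\nu_T$ is the conditional law of $(x_o,x_j)$ given $T$, then*

$$\frac12\tau\big(\log(2\pi eC)\big)\le\frac12\mathbb E\log\big(2\pi e\operatorname{Var}(x_o\mid T)\big)-\frac12\vec{\mathbb E}\,I(\nu_T). \tag{21}$$

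*Proof:* Assume first that $M$ is local. Let $(G_n,z_n)$ converge to $(T,\zeta)$, and let $M_n$ be $M$ evaluated on $G_n$. Set $C_n=\psi(M_n)$ and draw $x_n\sim\mathcal N(z_n,C_n)$. The spectra of the $C_n$ lie in a fixed compact subset of $(0,\infty)$.

Approximating $\log\psi$ uniformly by polynomials shows that the differential entropy satisfies

$$\frac{h(x_n)}n=\frac1{2n}\log\det(2\pi eC_n)\longrightarrow\frac12\tau\big(\log(2\pi eC)\big). \tag{22}$$

Approximating $\psi$ in the same way shows that the entries of $C_n$ are uniformly close to local functions of $G_n$.

Fix a test, and consider the empirical laws of $(t(i),x_{n,i})$ over vertices and of $(c(i,j),x_{n,i},x_{n,j})$ over directed edges. By the preceding paragraph, their expectations converge to the corresponding laws on the tree. The empirical laws also converge in probability. Indeed, the Gaussian Poincaré inequality bounds the variance of the empirical average of a Lipschitz function by $O(1/n)$.

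Jensen's inequality gives

$$h(x_n)+\mathbb E\log\Big[W(x_n)\prod_i\gamma_{t(i)}(x_{n,i})\Big]\le\log Z.$$

We divide by $n$ and pass to the limit. This is justified because the coordinates of $x_n$ have bounded fourth moments, each $\log K_c$ is bounded, and the limiting laws give no mass to the grid lines.

Let $\pi_c=\vec{\mathbb E}\,\mathbf 1\{c(o,j)=c\}$. For $\pi_c>0$, let $\nu_c$ be the law of $(x_o,x_j)$ given color $c$. By (22) and typicality,

$$\frac12\tau\big(\log(2\pi eC)\big)\le-\mathbb E\log\gamma_{t(o)}(x_o)-\frac12\sum_c\pi_c\Big[\int\log K_c\,d\nu_c-\log\iint K_c\,d\nu_c^1d\nu_c^2\Big].$$

We now optimize over tests of radius $R$. For $\gamma_t$, approximate the Gaussian with the conditional mean and variance of $x_o$. For $K_c$, approximate the ratio of the cell probabilities under $\nu_c$ and $\nu_c^1\otimes\nu_c^2$, and then refine the grid. These ratios are positive because $\nu_c$ has a positive density. They have the required symmetry because $\nu_{\bar c}$ is the reflection of $\nu_c$. The result is

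$$\frac12\tau\big(\log(2\pi eC)\big)\le\frac12\mathbb E\log\big(2\pi e\operatorname{Var}(x_o\mid t(o))\big)-\frac12\vec{\mathbb E}\,I(\nu_{c(o,j)}).$$

Let $R\to\infty$. By martingale convergence, the variance converges to $\operatorname{Var}(x_o\mid T)$, and it stays in a compact subset of $(0,\infty)$. Likewise, $\nu_{c(o,j)}\to\nu_T$ weakly, almost everywhere. Lower semicontinuity and Fatou's lemma give (21).

For general $M$, apply (21) to the local operators $M^{(k)}$. The entries of $\psi(M^{(k)})$ and $\log\psi(M^{(k)})$ converge boundedly to those of $C$ and $\log C$. A second use of lower semicontinuity and Fatou's lemma completes the proof. ∎

### C. Expansion at the Fixed Point

It suffices to prove (16) when $M\succeq aI$, since we can apply that case to $M+aI$ and let $a\downarrow0$.

Apply Lemma 2 to the limit field $t\zeta$, with $0<t<1$ and $\psi(u)=1/\max(u,a)$. Then $C=\Sigma$. Subtracting $t\,\mathbb E[\zeta_i\mid T]$ from each $x_i$ changes neither the conditional variance nor $I(\nu_T)$. We may therefore compute with $x=\xi+t\zeta'$, where $\zeta'_i=\zeta_i-\mathbb E[\zeta_i\mid T]$.

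The vertex term satisfies

$$\log\operatorname{Var}(x_o\mid T)=\log(\Sigma_{oo}+t^2Y_{oo})\le\log\Sigma_{oo}+t^2\,\frac{Y_{oo}}{\Sigma_{oo}}. \tag{23}$$

For the edge term, use (20) with $K$ equal to the density of $\mathcal N(0,\Sigma_{[oj]})$ divided by that of $\mathcal N(0,D_{[oj]})$. Write $\rho^2=\Sigma_{oj}^2/(\Sigma_{oo}\Sigma_{jj})$. Then

$$\log K(v)=-\tfrac12\log(1-\rho^2)-\tfrac12v^TQ_{[oj]}v.$$

Since $\operatorname{tr}(Q_{[oj]}\Sigma_{[oj]})=2-2=0$, we obtain

$$\int\log K\,d\nu_T=-\frac12\log(1-\rho^2)-\frac{t^2}2\operatorname{tr}(Q_{[oj]}Y_{[oj]}). \tag{24}$$

To evaluate the second term of (20), let $u\in\mathbb R^2$ and $D=D_{[oj]}$. Then

$$\mathbb E_{v\sim\mathcal N(u,D)}K(v)=\mathbb E_{v\sim\mathcal N(0,\Sigma_{[oj]})}e^{u^TD^{-1}v-\frac12u^TD^{-1}u}=e^{\kappa u_1u_2},\qquad\kappa=\frac{\Sigma_{oj}}{\Sigma_{oo}\Sigma_{jj}}.$$

The product $\nu_T^1\otimes\nu_T^2$ is a mixture of the laws $\mathcal N(u,D)$. In this mixture, $u_1$ and $u_2$ are independent, with the conditional laws of $t\zeta'_o$ and $t\zeta'_j$. Both are centered and $O(t)$, and $\kappa$ is bounded. Hence, uniformly in the tree,

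$$\iint K\,d\nu^1_Td\nu^2_T=1+O(t^4). \tag{25}$$

Combining these estimates,

$$\begin{aligned}
H_B(\Sigma)&\overset{(a)}=\tfrac12\tau\big(\log(2\pi e\Sigma)\big)\\
&\overset{(b)}\le H_B(\Sigma)+\frac{t^2}2\Big[\mathbb E\frac{Y_{oo}}{\Sigma_{oo}}+\frac12\vec{\mathbb E}\operatorname{tr}(Q_{[oj]}Y_{[oj]})\Big]+O(t^4)\\
&\overset{(c)}=H_B(\Sigma)+\frac{t^2}2\langle M,Y\rangle+O(t^4),
\end{aligned}$$

where (a) is (15); (b) follows from (20), (21) and (23)–(25); and (c) is (19). Dividing by $t^2$ and letting $t\to0$ proves (16).

## Appendix C: Proof of Theorem 2

### A. Duality on the Tree

Call a pair $(M,\mu)$, consisting of a tree operator and a real number, a *certificate* if

1. $M\succeq0$ almost surely, and
2. $\mathbb E[f_o(Mf)_o]+\mu(\mathbb Ef_o)^2\ge0$ for every bounded measurable function $f_i=f(T,i)$.

For a kernel $Y$ with $Y_{oo}\in[0,1]$ and $|Y_{oj}|\le1$, and for $y\in[0,1]$, define

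$$J(Y,y):=\mathbb E\varphi_v(Y_{oo})+\tfrac12\vec{\mathbb E}\varphi_e(Y_{oj})+\varphi_0(y).$$

**Lemma 3.** *If such a pair satisfies $\langle M,Y\rangle+\mu y\ge0$ for every certificate $(M,\mu)$, then $J(Y,y)\le V^*_\Delta$.*

*Proof:* The *profile* of a local rule on $T$, feasible or not, is the pair consisting of the kernel $\mathbb E[\sigma_i^T\sigma_j\mid T]$ and the number $\|\mathbb E\sigma_o\|^2$. Profiles form a convex cone, because rules can be scaled and concatenated. Let $\mathcal K$ be the closure of this cone in the $L^1$ norm.

A continuous linear functional on the space of such pairs is given by a tree operator $M$ and a number $\mu$. We show that if it is nonnegative on $\mathcal K$, then $(M,\mu)$ is a certificate.

For condition 2, use the deterministic scalar rules $\mathbb E[f_o\mid B_R(o)]$ and let $R\to\infty$.

For condition 1, let $\varepsilon$ be a field of independent signs generated from the marks, and let $r$ be a polynomial. The rule $\sigma=r(M^{(k)})\varepsilon$ is local, bounded and centered. Hence $\tau(M\,r(M^{(k)})^2)\ge0$. Letting $k\to\infty$ gives $\tau(M\,r(M)^2)\ge0$ for every polynomial $r$. The expected spectral measure of $M$ at the root is therefore supported on $[0,\infty)$. By unimodularity, the spectral measure at every vertex is almost surely supported there. Thus $M\succeq0$.

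The Hahn–Banach theorem now gives $(Y,y)\in\mathcal K$. Choose rules whose profiles converge to $(Y,y)$. Replace each rule by the concatenation of $m$ copies that use independent marks, scaled by $m^{-1/2}$. This preserves the profile. As $m\to\infty$, the quantities $\|\sigma_o\|^2$ and $\sigma_o^T\sigma_j$ converge in $L^1$ to their conditional means. We thus obtain rules for which

$$\|\sigma_o\|^2\to Y_{oo},\qquad\sigma_o^T\sigma_j\to Y_{oj}\quad\text{in }L^1,\qquad\|\mathbb E\sigma_o\|^2\to y.$$

Finally, project $\sigma_o$ onto the unit ball. The mean squared change is at most $\mathbb E(\|\sigma_o\|^2-1)_+$, which tends to zero. By the Cauchy–Schwarz inequality and the degree bound, the three limits are unaffected. The projected rules are feasible, and their values tend to $J(Y,y)$. ∎

### B. The Upper Bound for Bounded Degrees

Let $G_n$ be typical, and let $X_n$ be optimal for (1). Pass to a subsequence along which the following three conditions hold:

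- $\mathrm{OPT}(G_n)$ tends to its upper limit;
- $\mathbf 1^TX_n\mathbf 1/n^2$ tends to some $y$;
- $G_n$, marked with the diagonal and edge entries of $X_n$, converges locally to some $(T,X)$.

Set $Y_{ij}=\mathbb E[X_{ij}\mid T]$. By concavity and Jensen's inequality,

$$\lim\mathrm{OPT}(G_n)\le J(Y,y). \tag{26}$$

We verify the hypothesis of Lemma 3. Fix a certificate $(M,\mu)$. For any limit field $\zeta$, write $f_i=\mathbb E[\zeta_i\mid T]$. Then

$$\mathbb E[\zeta_o(M\zeta)_o]+\mu(\mathbb E\zeta_o)^2=\Big[\mathbb E[f_o(Mf)_o]+\mu(\mathbb Ef_o)^2\Big]+\big\langle M,\operatorname{Cov}(\zeta\mid T)\big\rangle\ge0. \tag{27}$$

The first term is nonnegative by condition 2, and the second by Theorem 1.

Let $\eta_k=\mathbb E|M_{oo}-M_{oo}^{(k)}|+\vec{\mathbb E}|M_{oj}-M_{oj}^{(k)}|$, so that $\eta_k\to0$. For all $k$ and $L$,

$$\liminf_n\ \min_{z\in[-L,L]^n}\Big[\frac1nz^TM_n^{(k)}z+\mu\Big(\frac{\mathbf 1^Tz}n\Big)^2\Big]\ge-L^2\eta_k. \tag{28}$$

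Indeed, any subsequence of minimizers has a further subsequence converging to a limit field, to which (27) applies.

Now draw a vector from $\mathcal N(0,X_n)$, and clip its entries to $[-L,L]$ to obtain $z$. Since the diagonal of $X_n$ is at most one,

$$|\mathbb Ez_iz_j-(X_n)_{ij}|\le2\delta_L,\qquad\delta_L^2:=\mathbb E(|\mathcal N(0,1)|-L)_+^2.$$

Averaging the bracket in (28) over this $z$ and letting $n\to\infty$ gives

$$\langle M^{(k)},Y\rangle+\mu y\ge-L^2\eta_k-C\delta_L,$$

with $C$ independent of $k$ and $L$. Let $k\to\infty$ and then $L\to\infty$. We obtain $\langle M,Y\rangle+\mu y\ge0$.

Lemma 3 and (26) now give $\limsup\mathrm{OPT}(G_n)\le V^*_\Delta$ for every typical sequence. By Lemma 1,

$$\mathrm{OPT}(G^\Delta)\le V^*_\Delta+o_P(1). \tag{29}$$

### C. Removing the Truncation

Let $\epsilon_\Delta=\|\varphi_e\|_\infty\,\mathbb E[\deg(o)\mathbf 1\{\deg(o)>\Delta\}]$, with the degree computed in $\mathbb T$. Then $\epsilon_\Delta\to0$ as $\Delta\to\infty$. Counting the deleted edges gives

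$$\mathrm{OPT}(G)\le\mathrm{OPT}(G^\Delta)+\epsilon_\Delta+o_P(1).$$

A rule of radius $R$ on $T$ is also a rule of radius $R+1$ on $\mathbb T$, and its two values differ by at most $\epsilon_\Delta$. Hence $V^*_\Delta\le V^*+\epsilon_\Delta$. Together with (6) and (29), this yields

$$V^*-o_P(1)\le\mathrm{OPT}(G)\le V^*_\Delta+\epsilon_\Delta+o_P(1)\le V^*+2\epsilon_\Delta+o_P(1).$$

Letting $\Delta\to\infty$ proves (17). The same chain of inequalities shows that

$$V^*_\Delta\to V^*. \tag{30}$$

The last assertion of the theorem follows by choosing a feasible rule with $V(F)>V^*-\epsilon/2$.

## Appendix D: Proof of Theorem 3

Assume first that $d\theta^2<1$. Without its labels, $\mathbb T$ is the $\mathrm{Poisson}(d)$ Galton–Watson tree. Given this tree, the labels form a stationary tree-indexed Markov chain with transition matrix $P$. In this appendix, $T$ denotes the *unlabeled* truncated tree, which is the limit tree for $q=1$.

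A rule may ignore the labels, so the block model has at least the Erdős–Rényi value. By (30), it remains to show that a feasible rule on $T$ that reads the labels has value at most the $V^*_\Delta$ of the case $q=1$.

Let $\sigma$ be such a rule, with radius $R$. Averaging over labels and marks, define

$$f_i=\mathbb E[\sigma_i\mid T],\qquad C_{ij}=\mathbb E\big[(\sigma_i-f_i)^T(\sigma_j-f_j)\mid T\big]$$

for all pairs of vertices. The matrix $C$ is positive semidefinite, and $|C_{ij}|\le1$.

Suppose that $i$ and $j$ are at distance $\ell>2R$. Let $i'$ and $j'$ be the vertices on the path between them at distance $R$ from $i$ and $j$, respectively. By the Markov property, $C_{ij}$ is the expected inner product of a centered function of $s_{i'}$ and a centered function of $s_{j'}$. Each has $L^2$ norm at most one. Hence $|C_{ij}|\le\theta^{\ell-2R}$. The expected number of vertices at distance $\ell$ from the root is at most $d^\ell$. Therefore

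$$\mathbb E\sum_jC_{oj}^2<\infty. \tag{31}$$

Let $(M,\mu)$ be a certificate on $T$. Choose polynomials $r_k$ that converge uniformly to the square root on $[0,b]$, where $b$ is an almost sure bound on $\|M\|$. Set $S_k=r_k(M)$, which has finite range. Then

$$0\overset{(a)}\le\mathbb E\sum_{i,j}(S_k)_{oi}C_{ij}(S_k)_{jo}\overset{(b)}=\mathbb E\sum_jC_{oj}(S_k^2)_{jo}\overset{(c)}\longrightarrow\langle M,C\rangle,$$

where (a) holds because $C\succeq0$; (b) follows from (7); and (c) follows from (31), the Cauchy–Schwarz inequality and the uniform convergence $\|S_k^2-M\|\to0$.

Set $Y_{ij}=f_i^Tf_j+C_{ij}$ and $y=\|\mathbb Ef_o\|^2$. Applying condition 2 to each coordinate of $f$, and adding $\langle M,C\rangle\ge0$, gives $\langle M,Y\rangle+\mu y\ge0$. By Jensen's inequality, the value of $\sigma$ is at most $J(Y,y)$. By Lemma 3 with $q=1$, this is at most $V^*_\Delta$, as required.

Finally, suppose that $d\theta^2=1$. Replace $d_{ab}$ by $(1-\epsilon)d_{ab}+\epsilon d$. This preserves the expected degrees and multiplies $\theta$ by $1-\epsilon$. The two graphs can be coupled so that they differ in $O(\epsilon n)$ edges with probability tending to one. Their limits in Theorem 2 therefore differ by $O(\epsilon)$. Letting $\epsilon\to0$ completes the proof.
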